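\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Convergence and Euclidean invariance of the fractional $\Phi^4_3$ model at all couplings}
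\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the periodic lattice approximations of the fractional $\Phi^4$ measure on $\R^3$ converge for every exponent $s\in(3/4,1)$, every coupling constant and every renormalised mass, however the two cutoffs are removed. The limit is Euclidean invariant. It is the average of two non-Gaussian pure phases which satisfy all the Osterwalder--Schrader axioms, and the spontaneous magnetisation is continuous. We also identify the accumulation points for an arbitrary mass renormalisation. The proof combines a truncated flow equation with Gaussian domination and the Lee--Yang theorem.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Given $\eps\in2^{-\N_+}$ and $M\in\N_+$, write $\T=(\eps\Z)^3/(M\Z)^3$ and $\int_\T=\eps^3\sum_{x\in\T}$. Let $\Delta_\eps$ be the nearest-neighbour Laplacian. For $s\in(3/4,1]$, $\lambda>0$ and $r\in\R$ we consider the probability measure
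\begin{equation}\label{eq:measure}
\nu_{\eps,M,r}(\dd\varphi)\propto\exp\Big(-\int_\T\Big[\frac12\varphi(-\Delta_\eps)^s\varphi+\frac{1-r}2\varphi^2+\frac\lambda4\varphi^4\Big]\Big)\prod_{x\in\T}\dd\varphi(x).
\end{equation}
It becomes a measure on $\mathcal S'(\R^3)$ if we extend $\varphi$ periodically and set $\varphi(f)=\eps^3\sum_{x\in\eps\Z^3}\varphi(x)f(x)$. A \emph{scaling sequence} is a sequence $(\eps_n,M_n,r_n)$ with $\eps_n\to0$ and $M_n\to\infty$. We denote the corresponding measures by $\nu_n$.

Duch, Gubinelli and Rinaldi~\cite{DGR} proved that the measures~\eqref{eq:measure} are tight for a suitable choice of $r=r_{\eps,M}$. They showed that the accumulation points are translation invariant and reflection positive, with quartic exponential tails. They conjectured Euclidean invariance, and left open uniqueness of the limit and clustering. Our main result settles these questions in the fractional regime.

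\begin{theorem}\label{thm:main}
Fix $s\in(3/4,1)$ and $\lambda>0$. There are numbers $r^*_{\eps,M}$ and probability measures $\nu_\mu,\nu^+_\mu,\nu_\mu^-$ on $\mathcal S'(\R^3)$, indexed by $\mu\in\R$, with the following properties.
\begin{enumerate}[(a)]
\item Take any scaling sequence and put $\mu_n=r_n-r^*_{\eps_n,M_n}$. If $\mu_n\to\mu\in\R$, then $\nu_n$ converges weakly to $\nu_\mu$. If $\mu_n\to-\infty$, then $\nu_n$ converges to the Dirac mass at the zero field. If $\mu_n\to+\infty$, then no subsequence converges.
\item We have $\nu_\mu=\frac12(\nu_\mu^++\nu_\mu^-)$, and $\nu_\mu^-$ is the image of $\nu_\mu^+$ under $\varphi\mapsto-\varphi$.
\item Each $\nu\in\{\nu_\mu,\nu_\mu^+,\nu_\mu^-\}$ is invariant under all isometries of $\R^3$, reflection positive and non-Gaussian. It satisfies
\begin{equation}\label{eq:laplace}
\log\int e^{\varphi(f)}\,\nu(\dd\varphi)\le C_\mu\big(\|f\|_{L^1}+\|f\|_{L^{4/3}}^{4/3}\big),\qquad f\in\mathcal S(\R^3),
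\end{equation}
and, for all $a>3/8$, $b>3/2$ and sufficiently small $\theta>0$,
\begin{equation}\label{eq:tails}
\int\exp\big(\theta\|(1+|\cdot|)^{-b}(1-\Delta)^{-a}\varphi\|_{L^2}^4\big)\,\nu(\dd\varphi)<\infty.
\end{equation}
The measures $\nu^\pm_\mu$ are mixing. Hence they satisfy the axioms \textup{OS0--OS4} of~\cite[Section~6.1]{GJ}.
\item The mean $m^*(\mu)$ of the field under $\nu_\mu^+$ is a continuous nondecreasing function of $\mu$. There is $\mu_c\in\R$ such that $m^*(\mu)=0$ and $\nu_\mu^+=\nu_\mu^-$ for $\mu\le\mu_c$, while $m^*(\mu)>0$ for $\mu>\mu_c$.
\end{enumerate}
\end{theorem}

\begin{proof}
The phases $\nu_\mu^\pm$ are constructed in Section~\ref{sec:field}. Convergence for finite $\mu$ and item (b) are proved in Section~\ref{sec:zero}. Item (c) is proved in Sections~\ref{sec:tight} and~\ref{sec:phases}. Item (d) and the rest of (a) are proved in Section~\ref{sec:transition}.
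\end{proof}

By (a) and (c), every accumulation point along a scaling sequence is Euclidean invariant, \emph{whatever the mass renormalisation}. This applies in particular to the family of~\cite{DGR}. Indeed, the measure with parameters $(\lambda,m,r)$ considered there turns into~\eqref{eq:measure} with parameters $(\lambda/2,r+1-m^2)$ when the field is multiplied by $\sqrt2$. The embedding into $\mathcal S'(\R^3)$ used there replaces $f$ by functions $f_\eps$ which tend to $f$ in $\mathcal S(\R^3)$, and this affects none of our arguments.

For the ordinary Laplacian we obtain less.

\begin{theorem}\label{thm:local}
Let $s=1$ and $\lambda>0$. There are numbers $r^*_{\eps,M}$ and measures $\nu_\mu^\pm$ for which item \textup{(c)} holds, with $\nu_\mu:=\frac12(\nu_\mu^++\nu_\mu^-)$. The assertions in \textup{(a)} about $\mu_n\to\pm\infty$ hold. The function $m^*$ is nondecreasing and $\mu_c=\inf\{\mu:m^*(\mu)>0\}$ is finite. If $\mu_n\to\mu$ and $m^*(\mu)=0$, in particular if $\mu<\mu_c$, then $\nu_n\to\nu_\mu=\nu^+_\mu=\nu_\mu^-$.
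\end{theorem}

The two theorems are proved together. For $s=1$ we do not prove convergence in zero external field when $m^*(\mu)>0$, nor continuity of $m^*$. The one step which needs $s<1$ is pointed out in Remark~\ref{rem:s1}. In a nonzero external field, convergence and Euclidean invariance hold for all $s\in(3/4,1]$ and all $\mu$ (Proposition~\ref{prop:field}). Our method depends on correlation inequalities and does not cover the vector model, which is also treated in~\cite{DGR}.

The fractional model was studied with an ultraviolet cutoff by Brydges, Mitter and Scoppola~\cite{BMS}. Gubinelli and Hofmanov\'a~\cite{GH} proved tightness for $s$ close to $1$. Esquivel and Weber~\cite{EW} obtained a priori bounds for the dynamics on a torus for all $s\in(3/4,1)$. In two dimensions, Duch and Gubinelli~\cite{DG} recently proved exponential decay of correlations for a fractional model at small coupling in the Wick-ordering regime. For $s=1$, Euclidean invariant states are classical at weak coupling~\cite{FO,MS} and, with suitable boundary conditions, at all couplings~\cite{SS,Park}. Duch, Hairer, Yi and Zhao~\cite{DHYZ} recovered the axioms at weak coupling from the dynamics, and quartic tails go back to Hairer and Steele~\cite{HS}. For $s<1$ in three dimensions we know of no earlier proof of convergence or of rotation invariance, at any positive coupling.

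The proof has three steps.
\begin{enumerate}[(1)]
\item Gaussian domination bounds all nonzero Fourier modes of the field, for every value of $r$. These bounds are enough to control the error in a truncated solution of Polchinski's equation. We obtain upper and lower variational bounds for the pressure at a small fixed scale, with errors that are small per unit volume. The same bounds control the zero mode.
\item A competitor for the variational problem can be cut into cubes, rotated, and pasted into any other large torus with any other small mesh. Thus the pressure converges and its limit is rotation invariant. In a nonzero external field the same follows for the measures.
\item To remove the field, we weaken the long-range couplings by $\eta$ and apply a field $y\eta$. For large $y$ the field compensates for the weakening, and the magnetisation tends to $m^*$ as $\eta\to0$. The Lee--Yang theorem extends this to all $y>0$. It follows that the long-range order in zero field is exactly $(m^*)^2$.
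\end{enumerate}

\noindent\textbf{Comparison with other approaches.} We use no stochastic PDE, and we do not use the main theorem of~\cite{DGR}. We do take from~\cite{DGR} the idea of solving a flow equation~\cite{Pol,Duch} to finite order and controlling the remainder by a nonperturbative bound. There the bound comes from the maximum principle, here from reflection positivity. The variational treatment of the pressure is due to Barashkov and Gubinelli~\cite{BG}. It was combined with an approximate Polchinski equation by Gubinelli and Meyer~\cite{GM}; see also~\cite{BBD}. The passage from the pressure to the measures follows Lebowitz and Martin-L\"of~\cite{LML}.

At a fixed mesh, the classification of translation invariant states and the continuity of the transition are known for the Ising model~\cite{Bod,ADS,Rao} and for the $\varphi^4$ model~\cite{GPPS}. Those proofs use percolation arguments and do not provide estimates uniform in $\eps$. Step (3) replaces them. It uses a differential inequality of Aizenman, Barsky and Fern\'andez~\cite{ABF}, but we have not found the continuation argument in the literature.

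\medskip\noindent\textbf{Plan of the paper.} Section~\ref{sec:construction} states three estimates and derives the main theorems from them. The estimates are proved in Sections~\ref{sec:apriori}, \ref{sec:pressure} and~\ref{sec:flow}. The last of these sections is independent of the other two. Kernel bounds are collected in Appendix~\ref{app}.

\subsection{Preliminaries and notation}

From now on $s\in(3/4,1]$ and $\lambda>0$ are fixed. All implicit constants may depend on them, and are uniform in $\eps$ and $M$. Norms $\|\cdot\|_q$, scalar products, kernels and gradients $\nabla$ refer to the measure $\int_\T$. Test functions on $\R^3$ are restricted to the lattice and periodised. We write $|x|$ for the distance to $0$ in $\T$, $\one$ for the kernel of the identity, and $H(\cdot|\cdot)$ for relative entropy.

\paragraph{Parameters.} Put
\[
\beta=\tfrac32-s,\qquad\delta=4s-3=2s-2\beta,\qquad\gamma=\beta+\tfrac\delta8,\qquad N=\lceil12/\delta\rceil,\qquad p=N(2N+1).
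\]
Then $s-\gamma=3\delta/8$ and $4\gamma=3-\delta/2$. Fix $\delta'\in(7\delta/8,\delta)$ with $2s/\delta'\notin\N$, and fix $\vartheta\in(2s-\delta',2s)$. Note that $\vartheta>1$. We set
\[
\cA=(-\Delta_\eps)^s,\qquad K=1+\cA,\qquad P_t=e^{-tK},\qquad\ell_t=\eps\vee t^{1/2s},\qquad R_t=\ell_t^{-\gamma}.
\]

\paragraph{Kernels.} A kernel of degree $i$ is a symmetric translation invariant function $v$ on $\T^i$. It defines the polynomial $\langle v,\varphi^{\otimes i}\rangle$ and has the norms
\[
\|v\|_{(t)}=\int_{\T^{i-1}}|v(0,x_2,\dots,x_i)|\big(1+\ell_t^{-1}\diam\{0,x_2,\dots,x_i\}\big)^\vartheta\,\dd x_2\cdots\dd x_i,
\]
which are nonincreasing in $t$. We use the same norms for kernels which are not symmetric, and we identify kernels of degree two with functions of one variable. H\"older's inequality gives $|\langle v,\varphi^{\otimes i}\rangle|\le\|v\|_{(t)}\|\varphi\|_i^i$. We say that kernels \emph{converge weakly} along a scaling sequence if the signed measures $v(0,\cdot)$, placed on $([-M/2,M/2)^3)^{i-1}$, converge against bounded continuous functions.

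\paragraph{Tilted measures.} We write $\nu$ for the measure~\eqref{eq:measure} with $r=r^*_{\eps,M}+\mu$, where $r^*_{\eps,M}$ is defined in Section~\ref{sec:flow}. For a $C^1$ function $G$ of the field we put
\[
\nu^G=\frac{e^G\nu}{\nu(e^G)},\qquad\Pi(G)=M^{-3}\log\nu(e^G).
\]
If $G=h\int_\T\varphi$, we write $\nu^h$ and $\Pi(h)$. Further,
\[
X=M^{-3}\int_\T\varphi,\qquad m(h)=\nu^h(X)=\Pi'(h),\qquad\chi=m'(0).
\]

\paragraph{Correlation inequalities.} The off-diagonal entries of $\cA$ are nonpositive. We use the following standard facts, which remain true if $\cA$ is replaced by any symmetric translation invariant matrix with this property. See~\cite{SG,FFS}, and~\cite{BFS} for the lower bound in (C5).
\begin{enumerate}[(C1)]
\item (FKG) Increasing functions are positively correlated under $\nu^h$, $h\in\R$.
\item (Griffiths) For $h\ge0$, monomials in $\varphi$ have nonnegative expectations and covariances. In particular, their expectations increase with $\mu$.
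\item (GHS) For $h\ge0$, third cumulants of the field are nonpositive. In particular, $m$ is concave on $[0,\infty)$.
\item (Lee--Yang) There are $\theta_j>0$ with $m(h)=M^{-3}\sum_j2h/(h^2+\theta_j^2)$.
\item (Lebowitz and skeleton inequalities) For $h=0$, fourth cumulants of the field are nonpositive, and $m'''(0)\ge-6\lambda\chi^4$.
\end{enumerate}
The off-diagonal part of $-\cA$ is reflection positive for planes between sites (Lemma~\ref{lem:kernel}(e)). By~\cite{FSS,FILS}, see also~\cite{Biskup}, the following then holds for all $h\in\R$.
\begin{enumerate}[(C1),resume]
\item The measure $\nu^h$ is reflection positive for these planes. For every $g:\T\to\R$ we have Gaussian domination and the chessboard estimate:
\[
\nu^h\big(e^{\varphi(g)-X\int g}\big)\le e^{\sigma(g)^2/2},\qquad\log\nu^h\big(e^{\varphi(g)}\big)\le\int_\T\big[\Pi(h+g(x))-\Pi(h)\big]\,\dd x.
\]
\end{enumerate}
Here $\sigma(g)^2=M^{-3}\sum_{k\ne0}|\hat g(k)|^2/\hat\cA(k)$, and $\hat\cA(k)\asymp|k|^{2s}$ is the symbol of $\cA$. Splitting the sum at $|k|=1/L$ gives
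\begin{equation}\label{eq:sigma}
\sigma(g)^2\lesssim L^{2s-3}\|g\|_1^2+L^{2s}\|g\|_2^2,\qquad L>0.
\end{equation}

\begin{lemma}\label{lem:compare}
\begin{enumerate}[(a)]
\item If $h_-\le\nabla G\le h_+$, then $\nu^{h_-}\preceq\nu^G\preceq\nu^{h_+}$ in the stochastic order. If $G'$ obeys the same bounds and $|\nabla F|\le\bar g$ for a deterministic function $\bar g$, then
\begin{equation}\label{eq:compare}
|\nu^G(F)-\nu^{G'}(F)|\le2\|\bar g\|_1\big(m(h_+)-m(h_-)\big).
\end{equation}
\item If $|\nabla G|\le h$ with $h\ge1$, then
\[
\|\varphi(g)\|_{L^p(\nu^G)}\lesssim(1+m(h))\|g\|_1+\begin{cases}\sigma(g)&\text{for }g\ge0,\\ \|g\|_2&\text{for all }g.\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The density of $\nu^G$ is increasing with respect to $\nu^{h_-}$ and decreasing with respect to $\nu^{h_+}$, so the ordering follows from (C1). Both functions $\varphi(\bar g)\pm F$ are increasing. Hence $|\nu^G(F)-\nu^{h_-}(F)|\le(\nu^G-\nu^{h_-})(\varphi(\bar g))\le\|\bar g\|_1(m(h_+)-m(h_-))$, which gives~\eqref{eq:compare}.

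For $g\ge0$, item (a) and the symmetry $\varphi\mapsto-\varphi$ reduce (b) to the measure $\nu^h$. By (C6) it then suffices to bound $X$. Concavity gives $\nu^h(e^X)\le e^{m(h+1)}\le e^{2m(h)}$. Also $\nu^h(X<-u)\le\nu^h(X>u)$ for $u\ge0$. Thus $\|X\|_{L^p(\nu^h)}\lesssim1+m(h)$. For general $g$, split $g=g_+-g_-$ and use~\eqref{eq:sigma} with $L=1$.
\end{proof}

\section{Construction of the measure}\label{sec:construction}

\subsection{Scale decomposition}

Let $T\in(0,1]$, and let $Q_T$ be the centred Gaussian measure with covariance $P_TK^{-1}$. Let $\zeta_T$ be a centred Gaussian field with covariance $(P_T-P_{2T})K^{-1}$, independent of $\varphi$. The field at scale $\ell_T$ is $\Phi=P_T\varphi+\zeta_T$. We write $\rho_G$ for its law when $\varphi$ has law $\nu^G$, and we set
\[
G_T(\varphi)=\log\E\,e^{G(P_T\varphi+\zeta_T)},
\]
where the expectation is over $\zeta_T$ only. With any field $\Phi$ we associate
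\[
\Psi=P_{T/4}^{-1}\Phi,\qquad\xi=K^{1/2}P_{T/2}^{-1}\Phi.
\]
Under $Q_T$, the field $\xi$ is the white noise on $\T$. Under $\rho_G$ we have
\begin{equation}\label{eq:xi}
\xi=K^{1/2}P_{T/2}\varphi+\xi^0,
\end{equation}
where $\xi^0$ is centred Gaussian with covariance $1-P_T$ and is independent of $\varphi$. We measure the size of a law $\rho$ of $\Phi$ by
\[
\|\rho\|=\big(M^{-3}\E_\rho\|\Psi\|_p^p\big)^{1/p}.
\]
This also controls $\Phi$, since $\|\Phi\|_p\le\|\Psi\|_p$.

\subsection{Main estimates}

The first estimate describes the pressure through an effective potential. It is proved in Section~\ref{sec:flow}.

\begin{theorem}\label{thm:effective}
There are numbers $r^*_{\eps,M}$, with $|r^*_{\eps,M}|\lesssim\eps^{-2\gamma+\delta/8}$, such that the following holds for all $T\in[\eps^{2s},1]$ and $|\mu|\le R_T^2$.
\begin{enumerate}[(a)]
\item There is a polynomial
\[
V_T(\Phi)=\int_\T\Big(\frac\lambda4\Phi^4-\frac\mu2\Phi^2\Big)+\sum_{i=2}^{2N+2}\langle w_i,\Psi^{\otimes i}\rangle,\qquad\|w_i\|_{(T)}\lesssim R_T^{4-i}\ell_T^{\delta/8}.
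\]
For fixed $T$, along a scaling sequence with $\mu_n\to\mu$, the kernels $w_i$ converge weakly. Their limits are $O(3)$-invariant and depend only on $T$ and $\mu$.
\item Put $\cJ(\rho)=M^{-3}[H(\rho|Q_T)+\E_\rho V_T]$. There is a number $c_T=c_T(\eps,M,\mu)$ with the following two properties. Let $A\ge1$, and let $|\nabla G|\le h$ with $h\ge1$. If $m(h)\le AR_T$, then $\|\rho_G\|\lesssim AR_T$ and
\begin{equation}\label{eq:upper}
c_T+\Pi(G)\le-\cJ(\rho_G)+M^{-3}\nu^G(G)+C_AT.
\end{equation}
If $\rho$ is any law with $\|\rho\|\le AR_T$, then
\begin{equation}\label{eq:lower}
c_T+\Pi(G_T)\ge-\cJ(\rho)+M^{-3}\E_\rho G-C_AT.
\end{equation}
\end{enumerate}
The constants do not depend on $T$, $\mu$ or $G$.
\end{theorem}

The second estimate is proved in Section~\ref{sec:apriori}.

\begin{theorem}\label{thm:apriori}
\begin{enumerate}[(a)]
\item For all $\mu\in\R$ and $h\ge0$ we have $m(h)\lesssim1+|\mu|^{1/2}+h^{1/3}$.
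\item There is $\mu_0$ such that, for $\mu_0\le|\mu|\le\eps^{-2\gamma}$, we have $\nu(X^2)\gtrsim\mu$ if $\mu>0$, and $\chi\lesssim|\mu|^{-1}$ if $\mu<0$.
\item Let $|\mu|\le\mu_1$ and $|\nabla G|\le h_1$. There is $T_0>0$ such that $H(\rho_G|Q_T)\lesssim M^3R_T^4$ for $\eps^{2s}\le T\le T_0$. Both $T_0$ and the constant depend only on $\mu_1$ and $h_1$.
\end{enumerate}
\end{theorem}

A \emph{cylinder function} is a function $F(\varphi)=f(\varphi(g_1),\dots,\varphi(g_l))$, where $g_j\in C_c^\infty(\R^3)$ and $f\in C^1$ has bounded gradient. For $O\in O(3)$ let $F^O(\varphi)=F(\varphi\circ O)$. Writing $\tau_x$ for translations, put
\[
G_{h,F}(\varphi)=h\int_\T\varphi+\int_\T F(\tau_x\varphi)\,\dd x.
\]
The gradient of the second term is bounded by a constant $C_F$. The third estimate is proved in Section~\ref{sec:pressure}.

\begin{theorem}\label{thm:pressure}
Along a scaling sequence with $\mu_n\to\mu\in\R$, the pressure $\Pi(G_{h,F})$ converges. The limit depends only on $\mu$, $h$ and $F$, and it is unchanged if $F$ is replaced by $F^O$.
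\end{theorem}

Until the end of Section~\ref{sec:phases} we fix a scaling sequence with $\mu_n\to\mu\in\R$. A subscript $n$ refers to its $n$-th member.

\subsection{Tightness and integrability}\label{sec:tight}

The chessboard estimate and Theorem~\ref{thm:apriori}(a) give, for $h$ in a bounded set,
\begin{equation}\label{eq:latticelaplace}
\log\nu_n^h\big(e^{\varphi(f)}\big)\lesssim\|f\|_1+\|f\|_{4/3}^{4/3}.
\end{equation}
This use of chessboard estimates is classical, see~\cite{FS}. The right-hand side is bounded in terms of a Schwartz seminorm of $f$. Hence the measures $\nu_n^h$ are tight, and convergence on bounded cylinder functions implies weak convergence and convergence of moments. The bound also allows us to replace a test function by a sequence converging to it. So reflection positivity and translation invariance pass from the lattice to all limits, and all limits satisfy~\eqref{eq:laplace}. These properties are preserved under further limits with $h$ bounded.

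By~\eqref{eq:laplace}, $\varphi(g)$ is defined for $g\in L^1\cap L^{4/3}$, and $\E e^{\theta\varphi(g)^4}<\infty$ for small $\theta$. For $a>3/8$ the kernel of $(1-\Delta)^{-a}$ lies in this space. Put $\psi=(1-\Delta)^{-a}\varphi$ and $w=(1+|\cdot|)^{-b}$. For $b>3/2$ we have $\int w^2<\infty$ and $\|w\psi\|_{L^2}^4\le\int w^2\int w^2\psi^4$. Jensen's inequality and translation invariance now yield~\eqref{eq:tails}.

\subsection{Convergence in an external field}\label{sec:field}

\begin{proposition}\label{prop:field}
For $h\ne0$ the measures $\nu_n^h$ converge to a Euclidean invariant measure $\nu^h_\mu$, which depends only on $\mu$ and $h$.
\end{proposition}

\begin{proof}
By symmetry we may assume $h>0$. Let $F$ be a cylinder function and $0<t\le h/(2C_F)$. Translation invariance gives $\partial_t\Pi_n(G_{h,tF})=\nu_n^{G_{h,tF}}(F)$. By~\eqref{eq:compare} and concavity,
\[
\big|\nu_n^{G_{h,tF}}(F)-\nu_n^h(F)\big|\lesssim_Fm_n(h+C_Ft)-m_n(h-C_Ft)\lesssim_Ft\,m_n(h)/h.
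\]
Integrating, we find
\[
\Big|\nu_n^h(F)-\frac{\Pi_n(G_{h,tF})-\Pi_n(h)}t\Big|\lesssim_{F,h}t,
\]
uniformly in $n$. Apply Theorem~\ref{thm:pressure} and let $t\to0$. We see that $\nu_n^h(F)$ converges, and that the limit is the same for all sequences and for $F$ and $F^O$.
\end{proof}

In particular, $m_n(h)$ converges for $h>0$ to a nondecreasing function $m_\mu(h)$. Let
\[
m^*=m^*(\mu)=\lim_{h\downarrow0}m_\mu(h).
\]
By~\eqref{eq:compare}, $\nu_\mu^h(F)$ is Cauchy as $h\downarrow0$. We define $\nu_\mu^\pm=\lim_{h\downarrow0}\nu_\mu^{\pm h}$. These measures are Euclidean invariant, have means $\pm m^*$, and are exchanged by $\varphi\mapsto-\varphi$. If $m^*=0$, then~\eqref{eq:compare} with $h_\pm=\pm h$ shows that they coincide.

\subsection{Convergence in zero field}\label{sec:zero}

\begin{proposition}\label{prop:lro}
We have $\limsup_n\nu_n(X^2)\le(m^*)^2$. If $s<1$ or $m^*=0$, then $\nu_n(X^2)\to(m^*)^2$, and $|X|\to m^*$ in probability.
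\end{proposition}

\begin{proof}
For $z>0$ we have $\nu_n(e^{zX})\le\exp(z\,m_n(z/M_n^3))$, so that $\limsup_n\nu_n(e^{zX})\le e^{zm^*}$. The law of $X$ is symmetric. Thus all its limits are supported in $[-m^*,m^*]$, and its moments are uniformly integrable. It remains to prove, for $s<1$, that
\begin{equation}\label{eq:lro}
\liminf_n\nu_n(X^2)\ge(m^*)^2.
\end{equation}

\emph{Step 1: weakening the couplings.} Fix $L\in\N_+$. Let $g$ be the indicator of a cube of side $L$, normalised by $\int g=1$, and put $I(\varphi)=\frac12\int_\T(g*\varphi)^2$. Define
\[
\Pi_n(\eta,h)=M_n^{-3}\log\nu_n\big(e^{-\eta I+h\int\varphi}\big),\qquad m_n(\eta,h)=\partial_h\Pi_n(\eta,h).
\]
The kernel of $I$ is nonnegative, bounded, and supported at distance at most $2L$ from the diagonal. By Lemma~\ref{lem:kernel}(e), the tilted measure is therefore ferromagnetic for $0\le\eta\le\eta_L$ and large $n$. So (C1)--(C4) apply to it. For $h\ge0$ we obtain
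\begin{equation}\label{eq:diffineq}
\partial_\eta\Pi_n\le-\tfrac12m_n^2,\qquad-m_n\,\partial_hm_n\le\partial_\eta m_n\le0.
\end{equation}
The first bound is Jensen's inequality. For the second, note that $\partial_\eta m_n=-\Cov(\varphi(0),I)$. By (C2) and (C3),
\[
0\le\Cov\big(\varphi(0),\varphi(x)\varphi(y)\big)\le m_n\Cov\big(\varphi(0),\varphi(x)\big)+m_n\Cov\big(\varphi(0),\varphi(y)\big),
\]
and we integrate this against the kernel of $I$.

\emph{Step 2: large $y$.} Let $\bar m=\sup_nm_n(0,1)$. By~\eqref{eq:diffineq}, $m_n$ is nondecreasing along lines of direction $(1,\bar m)$, as long as $0\le h\le1$. Hence, for $y>\bar m$, small $\eta$ and $0\le\eta'\le\eta$,
\[
m_n\big(0,(y-\bar m)\eta\big)\le m_n(\eta',y\eta)\le m_n(0,y\eta).
\]
Choose $\eta_n\to0$ so slowly that $m_n(0,y\eta_n)\to m^*$ for every $y>0$. Then
\begin{equation}\label{eq:largey}
\sup_{0\le\eta'\le\eta_n}|m_n(\eta',y\eta_n)-m^*|\to0\qquad\text{for every }y>\bar m.
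\end{equation}

\emph{Step 3: all $y$.} By (C4), the functions $y\mapsto m_n(\eta_n,y\eta_n)$ are holomorphic on $\{\operatorname{Re}y>0\}$ and have positive real part there. They are bounded at one point, so they form a normal family. By~\eqref{eq:largey} and Vitali's theorem they converge to $m^*$ on the whole half-plane.

Fix $y>\bar m$. On $(0,y]$ these functions are nonnegative and increasing, hence uniformly bounded. Bounded convergence gives
\[
\Pi_n(\eta_n,y\eta_n)-\Pi_n(\eta_n,0)=\eta_n\big(ym^*+o(1)\big),\qquad\Pi_n(0,y\eta_n)=\eta_n\big(ym^*+o(1)\big).
\]
By~\eqref{eq:diffineq} and~\eqref{eq:largey},
\[
\Pi_n(\eta_n,y\eta_n)-\Pi_n(0,y\eta_n)\le-\eta_n\big(\tfrac12(m^*)^2+o(1)\big).
\]
Together these relations show that $\Pi_n(\eta_n,0)\le-\eta_n(\frac12(m^*)^2+o(1))$. On the other hand, Jensen's inequality, (C6) and~\eqref{eq:sigma} give
\[
\Pi_n(\eta_n,0)\ge-\tfrac12\eta_n\,\nu_n\big(\varphi(g)^2\big)\ge-\tfrac12\eta_n\big(\nu_n(X^2)+CL^{2s-3}\big).
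\]
Letting $n\to\infty$ and then $L\to\infty$, we obtain~\eqref{eq:lro}.
\end{proof}

\begin{remark}\label{rem:s1}
Step 1 is the only place where $s<1$ is needed. For $s=1$ the perturbation $-\eta I$ makes some couplings negative, and the Lee--Yang theorem is lost.
\end{remark}

We can now prove that $\nu_n\to\frac12(\nu_\mu^++\nu_\mu^-)$ if $s<1$ or $m^*=0$. Both sides are even, so it is enough to consider a bounded even cylinder function $F$. Fix $z>0$ and put $h_n=z/M_n^3$. Proposition~\ref{prop:lro} gives
\[
\nu_n^{h_n}(F)=\frac{\nu_n(F\cosh zX)}{\nu_n(\cosh zX)}=\nu_n(F)+o(1),\qquad m_n(h_n)\to m^*\tanh(zm^*).
\]
For fixed $h>0$, we compare $\nu_n^{h_n}$ with $\nu_n^h$ by~\eqref{eq:compare} and find
\[
\limsup_n|\nu_n(F)-\nu_\mu^h(F)|\lesssim_Fm_\mu(h)-m^*\tanh(zm^*).
\]
Letting $h\downarrow0$ and $z\to\infty$ shows that $\nu_n(F)\to\nu_\mu^+(F)$, as required.

\subsection{The pure phases}\label{sec:phases}

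\paragraph{Mixing.} For $h>0$, concavity gives $\Var_{\nu_n^h}X=m_n'(h)/M_n^3\le m_n(h)/(hM_n^3)\to0$. Using (C6), and letting $n\to\infty$ and then $h\downarrow0$, we get
\[
\Var_{\nu_\mu^+}\varphi(g)\le\int_{\R^3}\frac{|\hat g(k)|^2}{|k|^{2s}}\frac{\dd k}{(2\pi)^3}.
\]
So the spectral measure of the covariance is absolutely continuous. By the Riemann--Lebesgue lemma, $\Cov(\varphi(g),\varphi(\tau_xg'))\to0$ as $|x|\to\infty$.

For cylinder functions $F,F'$, choose $\bar g,\bar g'\in C_c^\infty$ such that $\varphi(\bar g)\pm F$ and $\varphi(\bar g')\pm F'$ are increasing. As in~\cite{Newman}, (C1) implies $|\Cov(F,F')|\le\Cov(\varphi(\bar g),\varphi(\bar g'))$, and this passes to the limit. Applying it to translates of $F'$ shows that $\nu_\mu^\pm$ are mixing. This gives OS4, while OS0 and OS1 follow from~\eqref{eq:laplace}.

\paragraph{Non-Gaussianity.} A Gaussian measure which satisfies~\eqref{eq:laplace} is a Dirac mass. So if one of $\nu_\mu,\nu_\mu^\pm$ is Gaussian, then $\nu_\mu^+$ is a Dirac mass. Suppose this is the case. Choose $h_n\downarrow0$ so slowly that $\nu_n^{h_n}\to\nu_\mu^+$. Let $\rho_n$ be the corresponding laws of $\Phi$, for a small fixed $T$.

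We use the entropy inequality, \eqref{eq:xi}, and the bound $\log(1+x)\ge x-x^2/2$:
\[
H(\rho_n|Q_T)\ge-\tfrac12\E_{\rho_n}\|P_T\xi\|_2^2+\tfrac12\Tr\log(1+P_{2T})\ge\tfrac14\Tr P_{3T}-\tfrac12\nu_n^{h_n}\big(\|K^{1/2}P_{3T/2}\varphi\|_2^2\big).
\]
Divide by $M_n^3$ and expand the last term in Fourier modes. The zero mode contributes at most $\nu_n^{h_n}(X^2)\lesssim1$. By (C6), the modes $|k|>L$ contribute an amount which tends to zero as $L\to\infty$, uniformly in $n$. The modes $0<|k|\le L$ contribute at most $C_L\Var\varphi(g)$, where $g$ is a test function whose Fourier transform does not vanish on $\{|k|\le L\}$. This variance tends to zero by assumption. Therefore
\[
\liminf_nM_n^{-3}H(\rho_n|Q_T)\ge cT^{-3/2s}-C,
\]
with $c>0$ and $C$ independent of $T$. Since $4\gamma<3$, this contradicts Theorem~\ref{thm:apriori}(c) for small $T$.

\subsection{Phase transition and divergent masses}\label{sec:transition}

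By (C2), $m^*$ is nondecreasing. By Theorem~\ref{thm:apriori}(b) and Proposition~\ref{prop:lro}, $m^*(\mu)^2\gtrsim\mu$ for $\mu\ge\mu_0$. For $\mu\le-\mu_0$, concavity gives $m(h)\le\chi h\lesssim h$, so $m^*(\mu)=0$. Thus $\mu_c=\inf\{\mu:m^*(\mu)>0\}$ is finite.

Let $s<1$ and $\mu_n\to\mu$. By Proposition~\ref{prop:lro} we can choose $\eps_n\le1/n$ and $M_n\ge n$ such that the measure with parameters $(\eps_n,M_n,\mu_n)$ satisfies $|\nu_n(X^2)-m^*(\mu_n)^2|\le1/n$. These parameters form a scaling sequence, so also $\nu_n(X^2)\to m^*(\mu)^2$. Hence $m^*$ is continuous, and $m^*(\mu_c)=0$.

The two-point function of $\nu$ is nonnegative and positive definite. It follows that
\[
\Big(\int_\T g\Big)^2\nu(X^2)\le\nu\big(\varphi(g)^2\big)\le\chi\|g\|_2^2.
\]
Both $\chi$ and $\nu(X^2)$ increase with $\mu$. If $\mu_n\to-\infty$, Theorem~\ref{thm:apriori}(b) therefore gives $\chi_n\to0$, and the field converges to zero.

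If $\mu_n\to+\infty$, it gives $\nu_n(\varphi(g)^2)\to\infty$ for every test function $g\ge0$, $g\ne0$. By (C5), $\nu_n(\varphi(g)^4)\le3\nu_n(\varphi(g)^2)^2$. The Paley--Zygmund inequality then shows that $\varphi(g)$ is not tight along any subsequence. This completes the derivation of Theorems~\ref{thm:main} and~\ref{thm:local} from the three main estimates.

\section{A priori estimates}\label{sec:apriori}

Here we deduce Theorem~\ref{thm:apriori} from Theorem~\ref{thm:effective}. Given $R\in[1,\eps^{-\gamma}]$, we let $T\in[\eps^{2s},1]$ be the scale with $R_T=R$, and we write $\ell=\ell_T=R^{-1/\gamma}$.

\begin{lemma}\label{lem:classical}
Let $|\mu|\le R^2$, $h\ge0$ and $m(h\vee1)\le AR$. Let $\Phi=P_T\varphi+\zeta_T$, where $\varphi$ has law $\nu^h$. Then
\[
\E\Big[\frac\lambda4\Phi(0)^4-\frac\mu2\Phi(0)^2\Big]\le h\,m(h)-\frac{(\mu\vee0)^2}{4\lambda}+C_AR^4\ell^{\delta/8}.
\]
\end{lemma}

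\begin{proof}
Let $\rho$ be the shift of $Q_T$ by the constant $v=((\mu\vee0)/\lambda)^{1/2}\lesssim R$. Its entropy is $e^Tv^2M^3/2$. By Lemma~\ref{lem:kernel}(c), the variances of $\Phi(0)$ and $\Psi(0)$ under $\rho$ are $O(\ell^{-2\beta})=O(R^2\ell^{\delta/4})$. Hence $\|\rho\|\lesssim R$. By Theorem~\ref{thm:effective}(a) and~\eqref{eq:lower} with $G=0$,
\begin{equation}\label{eq:cT}
-c_T\le\cJ(\rho)+C\le-\frac{(\mu\vee0)^2}{4\lambda}+CR^4\ell^{\delta/8}.
\end{equation}
Insert this into~\eqref{eq:upper} with $G=h\int\varphi$. The entropy and $\Pi(h)$ are nonnegative and can be dropped. The terms containing $w_i$ contribute at most $C_AR^4\ell^{\delta/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
(a) We may assume $h\ge1$. Put $R=m(h)$ and suppose that $1+|\mu|^{1/2}+h^{1/3}\le\eta R$. We show that this is impossible for a sufficiently small constant $\eta$.

Integration by parts gives $h=(1-r)m(h)+\lambda\nu^h(\varphi(0)^3)$. By (C2), $\nu^h(\varphi(0)^3)\ge m(h)^3$. Hence $\lambda R^3\le h+(|\mu|+|r^*_{\eps,M}|)R$, and for small $\eta$ we get $R\lesssim\eps^{-\gamma+\delta/16}$. Since $R\ge1/\eta$, this forces $\eps$ to be small, and then $R\le\eps^{-\gamma}$.

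Lemma~\ref{lem:classical} now applies with $A=1$. We have $\E\Phi(0)=e^{-T}R$ and $\E\Phi(0)^2\lesssim R^2$. So
\[
\tfrac\lambda4e^{-4}R^4\lesssim\big(\eta^2+\eta^3+\eta^{\delta/(8\gamma)}\big)R^4,
\]
which is false for small $\eta$.

(b) Put $R=|\mu|^{1/2}$. By (a), Lemma~\ref{lem:classical} applies to all $h\in[0,R^3]$ with a fixed $A$.

Let $\mu>0$ be large and $h=0$. The lemma gives $\E\Phi(0)^2\ge\mu/(4\lambda)$. By (C6) and Lemma~\ref{lem:kernel}(c), $\E\Phi(0)^2\le\nu(X^2)+C\mu\ell^{\delta/4}$. Thus $\nu(X^2)\gtrsim\mu$.

Let $\mu<0$. The lemma gives $R^2m(h)^2\lesssim h\,m(h)+R^4\ell^{\delta/8}$, and hence
\begin{equation}\label{eq:mupper}
m(h)\le C_1\big(hR^{-2}+R\ell^{\delta/16}\big),\qquad0\le h\le R^3.
\end{equation}
For every value of $\mu$, on the other hand, (C4), the bound $(1+x)^{-1}\ge1-x$ and (C5) give
\begin{equation}\label{eq:mlower}
m(h)\ge\chi h+\tfrac16m'''(0)h^3\ge\chi h-\lambda\chi^4h^3,\qquad h\ge0.
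\end{equation}
Fix $C_2\ge4C_1$ with $2\lambda C_2^3\ge1$, and suppose that $\chi>C_2R^{-2}$. At fixed $\eps$ and $M$, the susceptibility $\chi$ is continuous in $\mu$ and tends to zero as $\mu\to-\infty$. So it equals $C_2R^{-2}$ at some $\mu'<\mu$. Apply~\eqref{eq:mlower} at $\mu'$ with $h=(2\lambda C_2^3)^{-1/2}R^3$. Since $m(h)$ increases with $\mu$, we obtain $m(h)\ge2C_1hR^{-2}$ at $\mu$. This contradicts~\eqref{eq:mupper} when $R$ is large.

(c) We may assume $h_1\ge1$. By (a), for small $T$ we have $|\mu|\le R_T^2$ and $m(h_1)\le R_T$. Jensen's inequality and~\eqref{eq:compare} give
\[
M^{-3}\nu^G(G)-\Pi(G)\le M^{-3}\big(\nu^G(G)-\nu(G)\big)\le4h_1m(h_1).
\]
Then~\eqref{eq:upper} and~\eqref{eq:cT} yield $\cJ(\rho_G)\lesssim R_T^4$. Finally, $|\E_{\rho_G}V_T|\lesssim M^3R_T^4$ by Theorem~\ref{thm:effective}(a).
\end{proof}

\section{Convergence of the pressure}\label{sec:pressure}

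Fix $h$, a cylinder function $F$ and $O\in O(3)$. Consider two scaling sequences whose renormalised masses tend to the same $\mu\in\R$. Objects belonging to the second sequence carry a prime, and we omit the indices $n,n'$. Put $G=G_{h,F}$ and $G'=G_{h,F^O}$, and let $h_1\ge1$ bound their gradients. Constants may now depend on $\mu$, $h$, $F$ and $O$.

By Theorem~\ref{thm:apriori}(a), for small $T$ and large $n,n'$ the hypotheses of Theorem~\ref{thm:effective} hold with $A=1$.

\subsection{Removing the smoothing}

\begin{lemma}\label{lem:smoothing}
We have $M^{-3}|\nu^G(G)-\E_{\rho_G}G|\lesssim\sqrt T$ and $\Pi(G_T)\le\Pi(G)+C\sqrt T$. The same bounds hold for the primed objects.
\end{lemma}

\begin{proof}
Let $g_j$ be the test functions in $F$. By Lemma~\ref{lem:kernel}(a), the $L^1$ and $L^2$ norms of $(P_T-1)g_j$ are $O(\sqrt T)$. By Lemma~\ref{lem:compare}(b),
\begin{equation}\label{eq:smooth}
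\nu^{\tilde G}\big(|G(P_T\varphi)-G(\varphi)|\big)\lesssim\sqrt TM^3\qquad\text{whenever }|\nabla\tilde G|\le h_1.
\end{equation}
The covariance of $\zeta_T$ has operator norm at most $T$. So $\E|G(\psi+\zeta_T)-G(\psi)|\lesssim\sqrt TM^3$, uniformly in $\psi$. This proves the first bound.

Gaussian concentration gives
\[
G_T(\varphi)\le\E\,G(P_T\varphi+\zeta_T)+\tfrac12Th_1^2M^3\le G(P_T\varphi)+C\sqrt TM^3.
\]
Jensen's inequality gives $\Pi(G_T)-\Pi(G)\le M^{-3}\nu^{G_T}(G_T-G)$. Since $P_T$ is a positive contraction, $|\nabla G_T|\le h_1$. We conclude by~\eqref{eq:smooth} with $\tilde G=G_T$.
\end{proof}

\subsection{Changing the lattice}

\begin{lemma}\label{lem:paste}
Fix a small $T$ and $\eta>0$, and put $\rho=\rho_G$. For all large $n$ and $n'$ there is a law $\rho'$ of a field on $\T'$ such that $\|\rho'\|^p\le\|\rho\|^p+\eta$ and
\[
\cJ'(\rho')-M'^{-3}\E_{\rho'}G'\le\cJ(\rho)-M^{-3}\E_\rho G+\eta.
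\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $T$.

\emph{Step 1: passing to the continuous torus.} Identify lattice functions with functions on $\R^3/M\Z^3$ that are constant on the cells $x+[0,\eps)^3$. Let $\Phi$ have law $\rho$. Add to the associated field $\xi$ an independent white noise, projected onto the functions with mean zero on every cell. We call the result $\xi$ again. Its law is invariant under $\Z^3$, and its entropy relative to white noise on $\R^3/M\Z^3$ is $H(\rho|Q_T)$. Conversely, a random field on the continuous torus defines lattice fields $\xi,\Psi,\Phi$ through its cell averages. This operation does not increase the entropy.

Call a field \emph{admissible} if it is the sum of a random function $b$ with $\sup_x\E|b(x)|^p\le C^p$ and a centred Gaussian field whose covariance is at most the identity. Our field $\xi$ is admissible for a suitable fixed $C$, by~\eqref{eq:xi} and Lemmas~\ref{lem:compare}(b) and~\ref{lem:kernel}(d). Every admissible field satisfies
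\begin{equation}\label{eq:admissible}
\big(\E|\xi(g)|^p\big)^{1/p}\lesssim\|g\|_{L^1}+\|g\|_{L^2}.
\end{equation}

\emph{Step 2: locality.} For an admissible $\xi$ and $x\in\T$, let $\mathfrak e(\xi;x)$ be the expectation of
\[
h\Phi(x)+F(\tau_x\Phi)-\frac\lambda4\Phi(x)^4+\frac{\mu_n}2\Phi(x)^2-\sum_i\int w_i(x,x_2,\dots,x_i)\Psi(x)\Psi(x_2)\cdots\Psi(x_i).
\]
Then $\E(G-V_T)=\int_\T\mathfrak e(\xi;x)\,\dd x$. Let $D$ be a cube of any orientation embedded in the torus, and view the restriction $\xi|_D$, extended by zero, as a field on $\R^3$. Define $\mathfrak e_\infty(\xi|_D;x)$, for $x\in\R^3$, by the same formula, with $\mu$, the limits of the kernels $w_i$, and the continuum operators $P_t$ and $K$.

We claim that for every $\eta_1>0$ there is $L_0$ such that, for large $n$,
\begin{equation}\label{eq:local}
|\mathfrak e(\xi;x)-\mathfrak e_\infty(\xi|_D;x)|\le\eta_1
\end{equation}
for all admissible $\xi$, all $D$, and all $x\in\T$ with $B(x,L_0)\subset D$.

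Indeed, $\Psi(y)$, $\Phi(y)$ and the arguments of $F(\tau_y\Phi)$ are obtained by testing $\xi$ against translates of functions which converge in $L^1\cap L^2$, by Lemma~\ref{lem:kernel}(d). By~\eqref{eq:admissible} they are bounded in $L^p$. For $|y-x|\le L_1$ they are as close as we wish in $L^p$ to their continuum versions built from $\xi|_D$, once $L_0$ and $n$ are large in terms of $L_1$. The part of $w_i$ where some $|x_j-x|>L_1$ has total variation $O(L_1^{-\vartheta})$. Finally, again by~\eqref{eq:admissible}, the continuum versions are uniformly continuous in $y$ with values in $L^p$. So their moments form a bounded equicontinuous family, and the weak convergence of $w_i$ is uniform on such a family. This proves~\eqref{eq:local}.

The argument also shows that $\mathfrak e$ is bounded and that $\mathfrak e_\infty(\xi|_D;\cdot)$ is uniformly continuous, uniformly in $\xi$ and $D$. All of this applies equally to $\E|\Psi(x)|^p$ in place of $\mathfrak e$, and to the primed objects.

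\emph{Step 3: pasting.} Take an integer $L\gg L_0$ and $D=[0,L)^3$. On each cube $O(D+Lz)$, $z\in\Z^3$, contained in $(0,M')^3$, place an independent rotated and translated copy of $\xi|_D$. On the rest of $\R^3/M'\Z^3$ place an independent white noise. The resulting field $\xi'$ is admissible with the same constant. Let $\rho'$ be the lattice law which it defines.

White noise is a product measure over disjoint sets. So relative entropy is superadditive, and it is additive for independent fields. The first torus contains $\lfloor M/L\rfloor^3$ disjoint integer translates of $D$. Therefore
\[
H(\rho'|Q'_T)\le(M'/L)^3\,\lfloor M/L\rfloor^{-3}H(\rho|Q_T).
\]
By Theorem~\ref{thm:apriori}(c), it follows that $M'^{-3}H(\rho'|Q_T')\le M^{-3}H(\rho|Q_T)+o(1)$ for fixed $L$.

Let $x'\in\T'$ lie in one of the cubes, at distance more than $L_0+1$ from its boundary. Let $x\in D$ be the corresponding point and $\bar x\in\T$ a nearest lattice point. The continuum kernels are $O(3)$-invariant, so~\eqref{eq:local} gives
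\[
|\mathfrak e'(\xi';x')-\mathfrak e_\infty(\xi|_D;x)|\le\eta_1,\qquad|\mathfrak e(\xi;\bar x)-\mathfrak e_\infty(\xi|_D;\bar x)|\le\eta_1.
\]
By translation invariance, $\mathfrak e(\xi;\bar x)=M^{-3}\E_\rho(G-V_T)$. The remaining points $x'$ form a fraction $O(L_0/L+L/M')$ of $\T'$. Hence
\[
\big|M'^{-3}\E_{\rho'}(G'-V_T')-M^{-3}\E_\rho(G-V_T)\big|\le2\eta_1+CL_0/L+o(1).
\]
The same bound holds for $|\,\|\rho'\|^p-\|\rho\|^p|$. Choose first $\eta_1$, then $L$, and then $n,n'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
Apply~\eqref{eq:upper} to the first sequence. Apply~\eqref{eq:lower} to the second, with the law $\rho'$ of Lemma~\ref{lem:paste}. This is allowed with a constant $A$ independent of $T$, because $\|\rho'\|\le\|\rho\|+1\lesssim R_T$. With Lemma~\ref{lem:smoothing} we obtain
\[
\limsup_{n,n'\to\infty}\big[c_T+\Pi(G)-c_T'-\Pi'(G')\big]\lesssim\sqrt T.
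\]
The same bound with $G=G'=0$ and the two sequences exchanged reads $\limsup(c_T'-c_T)\lesssim\sqrt T$. Add the two bounds and let $T\to0$. We get $\limsup[\Pi(G)-\Pi'(G')]\le0$. The reverse inequality follows by symmetry. Taking the two sequences equal and $O$ the identity shows that $\Pi(G)$ is Cauchy, and the general case gives the remaining assertions.
\end{proof}

\section{Analysis of the flow equation}\label{sec:flow}

This section proves Theorem~\ref{thm:effective}. It uses only Lemmas~\ref{lem:compare} and~\ref{lem:kernel}.

\subsection{Truncated flow equation}

Let $\mathcal L_t=\iint P_t(x-y)\nabla_x\nabla_y$. For $a=(a_1,a_2)\in\N_0^2$ with $1\le|a|=a_1+a_2\le N$, define even polynomials $U_t^a$ of the field, for $t\in[0,1]$, by
\begin{equation}\label{eq:flow}
\partial_tU_t^a=\frac12\mathcal L_tU_t^a-\frac12\sum_{b+c=a}\big(P_{t/2}\nabla U_t^b,P_{t/2}\nabla U_t^c\big).
\end{equation}
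The initial conditions are
\[
U_0^{(1,0)}=\frac14\int\varphi^4-\frac{r^{(1)}}2\int\varphi^2,\qquad U_0^{(0,1)}=-\frac12\int\varphi^2,\qquad U_0^{(j,0)}=-\frac{r^{(j)}}2\int\varphi^2\quad(j\ge2),
\]
and $U_0^a=0$ in all other cases. The numbers $r^{(j)}$ are chosen below. By induction, $U_t^a$ has degree at most $2a_1+2$. We write $v_t^{a,i}$ for its kernel of degree $i$. The system is triangular: $\partial_tv_t^{a,i}$ involves only $v_t^{a,i+2}$ and kernels of lower order $|b|<|a|$.

Put
\[
U_t=\sum_a\lambda^{a_1}\mu^{a_2}U_t^a,\qquad r^*_{\eps,M}=\sum_j\lambda^jr^{(j)}.
\]
Then $\nu$ is proportional to $e^{-U_0}$ times the Gaussian measure with covariance $K^{-1}$. Write $D_t^a=\lambda^{a_1}\mu^{a_2}P_{t/2}\nabla U_t^a$ and $D_t=\sum_aD_t^a$. Summing~\eqref{eq:flow}, we obtain
\begin{equation}\label{eq:error}
\partial_tU_t-\frac12\mathcal L_tU_t+\frac12\|D_t\|_2^2=\cE_t,\qquad\cE_t=\frac12\sum_{\substack{|b|,|c|\le N\\|b|+|c|>N}}(D_t^b,D_t^c).
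\end{equation}

\subsection{Inductive procedure}

The homogeneity of the kernel $v^{a,i}$ is
\[
[a,i]=-3+i\beta+\delta'a_1+2sa_2.
\]
Among the nonzero kernels of degree at least four, only $v^{(1,0),4}$ has nonpositive homogeneity, and this kernel does not depend on $t$. In degree two we have $[a,2]=-2s+\delta'a_1+2sa_2$. This vanishes only for $a=(0,1)$, and $v^{(0,1),2}$ does not depend on $t$ either. It is negative precisely for $a=(j,0)$ with $j\delta'<2s$.

For these $j$ we choose $r^{(j)}$ so that $\int v_1^{(j,0),2}=0$. This is possible because $\partial_tv_t^{(j,0),2}$ does not involve $r^{(j)}$. For all other $j$ we put $r^{(j)}=0$. The resulting number $r^*_{\eps,M}$ does not depend on $\mu$.

\begin{lemma}\label{lem:flow}
For $t\in(0,1]$ we have
\[
\|v_t^{a,i}\|_{(t)}\lesssim\ell_t^{[a,i]}\quad(i\ge4),\qquad\|P_{t/2}v_t^{a,2}\|_{(t)}\lesssim\ell_t^{[a,2]},\qquad|r^{(j)}|\lesssim\eps^{-2s+\delta'}.
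\]
For fixed $t$, the kernels in these bounds converge weakly as $\eps\to0$ and $M\to\infty$, and their limits are $O(3)$-invariant.
\end{lemma}

\begin{proof}
We use induction on $|a|$ and, for fixed $a$, downward induction on $i$. Write $v_t=v_t^{a,i}$ and $e=[a,i]$.

\emph{The right-hand side.} The first term of~\eqref{eq:flow} integrates two variables of $v_t^{a,i+2}$ against $P_t$. As $P_t\lesssim\ell_t^{-3}$, its norm is $O(\ell_t^{[a,i+2]-3})$. In the second term, each factor $P_{t/2}\nabla U^b_t$ has kernels of norm $O(\ell_t^{[b,i']})$. For $i'=2$ this is the induction hypothesis. For $i'\ge4$ it follows from the hypothesis and $\|P_{t/2}\|_{(t)}\lesssim1$. The two factors share one point, and the diameter of a union of two intersecting sets is at most the sum of their diameters. So the second term is a sum of kernels of norm $O(\ell_t^{[b,i']+[c,i'']})$ with $i'+i''=i+2$. Since $2\beta-3=-2s$, both exponents equal $e-2s$:
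\begin{equation}\label{eq:vdot}
\|\partial_tv_t\|_{(t)}\lesssim\ell_t^{e-2s}.
\end{equation}
We shall integrate this bound by means of
\begin{equation}\label{eq:integrals}
\int_0^t\ell_\tau^{u-2s}\,\dd\tau\lesssim\ell_t^u\quad(u>0),\qquad\int_t^1\ell_\tau^{u-2s}\,\dd\tau\lesssim\ell_t^u\quad(u<0).
\end{equation}

\emph{Degree $i\ge4$.} The constant kernel $v^{(1,0),4}$ satisfies the bound because $e<0$. In the other cases $e>0$ and $v_0=0$, so we integrate~\eqref{eq:vdot} from $0$.

\emph{Degree $i=2$.} The case $a=(0,1)$ is immediate. Otherwise put $\alpha_t=\int v_t$. Integrating~\eqref{eq:vdot} from $0$ if $e>0$, and from $1$ if $e<0$, gives $|\alpha_t|\lesssim\ell_t^e$ for $t\in[0,1]$. At $t=0$ this is the bound on $r^{(j)}$. Since $v_0=\alpha_0\one$, we can write
\begin{equation}\label{eq:twopoint}
P_{t/2}v_t=\alpha_tP_{t/2}+\int_0^tP_{t/2}\big(\partial_\tau v_\tau-\partial_\tau\alpha_\tau\one\big)\,\dd\tau.
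\end{equation}
The function $\partial_\tau v_\tau$ is even. So the integrand equals
\[
\frac12\int_\T\partial_\tau v_\tau(x)\big[P_{t/2}(\cdot+x)+P_{t/2}(\cdot-x)-2P_{t/2}\big]\,\dd x.
\]
By Lemma~\ref{lem:kernel}(b) and~\eqref{eq:vdot}, its norm $\|\cdot\|_{(t)}$ is $O(\ell_t^{-\vartheta}\ell_\tau^{e+\vartheta-2s})$. We have $e+\vartheta\ge\delta'-2s+\vartheta>0$, so~\eqref{eq:integrals} completes the induction.

\emph{Convergence.} We follow the same induction. For fixed $\tau>0$, the kernel $\partial_\tau v_\tau$ is built from kernels already known to converge. The operations involved are tensor products, linear changes of variables, integration, and multiplication by $P_\tau$. The last factor is bounded and converges locally uniformly, by Lemma~\ref{lem:kernel}(d). All the kernels involved have bounded total variation and bounded moments of order $\vartheta$. Their mass at distances comparable to $M$ therefore tends to zero, and periodisation has no effect in the limit. Thus $\partial_\tau v_\tau$ converges weakly.

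The $\tau$-integrals above converge by dominated convergence. Indeed, for $u>0$ we have $\ell_\tau^{u-2s}\le1+\tau^{u/2s-1}$, and the integrals over $[t,1]$ have bounded integrands. The limits satisfy the same recursion with the continuum kernel $P_t$. As this kernel is radial, they are $O(3)$-invariant.
\end{proof}

Since $2s-\delta'<2\gamma-\delta/8$, the lemma gives $|r^*_{\eps,M}|\lesssim\eps^{-2\gamma+\delta/8}$.

\subsection{Post-processing}

Let $t\le T$ and $|\mu|\le R_T^2\le R_t^2$. Since $\gamma>\beta$, the exponent $[a,i]-\gamma(i+2a_2)$ is smallest for $i=2a_1+2$. There it equals $-2s-2\gamma+a_1(\delta'-\delta/4)+3\delta a_2/4$. Hence
\begin{equation}\label{eq:power}
|\mu|^{a_2}\ell_t^{[a,i]}R_t^i\le\ell_t^{-2s}R_t^2\,\ell_t^{5\delta|a|/8}=R_t^4\,\ell_t^{5\delta|a|/8-3\delta/4}.
\end{equation}

Define $V_T=U_T-U_T(0)$. The kernels $v^{(1,0),4}$ and $v^{(0,1),2}$ give the two explicit terms in Theorem~\ref{thm:effective}(a). Let $w_i$ be the sum of the remaining kernels $\lambda^{a_1}\mu^{a_2}P_{T/4}^{\otimes i}v_T^{a,i}$. In degree two, $P_{T/4}^{\otimes2}v=P_{T/2}v$, so Lemma~\ref{lem:flow} applies to all of them. For $|a|\ge2$ the required bound follows from~\eqref{eq:power}. For the one remaining kernel, $v^{(1,0),2}$, we have $\ell_T^{-2s+\delta'}=R_T^2\ell_T^{\delta'-3\delta/4}\le R_T^2\ell_T^{\delta/8}$. Convergence follows from Lemma~\ref{lem:flow}. This proves Theorem~\ref{thm:effective}(a).

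Put $b_t=\ell_t^{-2s}R_t$. Let $\Phi_t$ be any random field with
\begin{equation}\label{eq:moment}
\big(M^{-3}\E\|\Phi_t\|_p^p\big)^{1/p}\le AR_t.
\end{equation}
The polynomial $D^a_t$ has degree at most $2N+1$, and $p=N(2N+1)$. So H\"older's inequality, Lemma~\ref{lem:flow} and~\eqref{eq:power} give
\[
\big(M^{-3}\E\|D_t^a(\Phi_t)\|_N^N\big)^{1/N}\lesssim_Ab_t\,\ell_t^{\delta|a|/2}.
\]
Moreover $b_t^2\ell_t^{\delta N/2}\le1$, because $\delta N/2\ge6>4s+2\gamma$. We deduce that
\begin{equation}\label{eq:errors}
\E|\cE_t(\Phi_t)|\lesssim_AM^3,\qquad\E\big\|(|D_t(\Phi_t)|-b_t)_+\big\|_2^2\le b_t^{2-N}\,\E\|D_t(\Phi_t)\|_N^N\lesssim_AM^3.
\end{equation}

\subsection{Variational bounds}

Let $\mathbf Q$ be the law of the process
\[
\Phi_t=\Phi_T+\int_t^TP_{\tau/2}\,\dd B_\tau,\qquad t\in[0,T],
\]
where $\Phi_T$ has law $Q_T$ and $B$ is an independent standard Brownian motion in $L^2(\T)$. Time runs from $T$ down to $0$. The covariance of $\Phi_t$ is $P_tK^{-1}$. Conditionally on $\Phi_0=\varphi$, the field $\Phi_t$ has the law of $P_t\varphi+\zeta_t$.

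Let $\mathbf P$ be a law on paths with $H(\mathbf P|\mathbf Q)<\infty$, and let $\rho$ be the law of $\Phi_T$ under $\mathbf P$. By F\"ollmer's form of Girsanov's theorem~\cite{Fol,Leh}, there is a drift $u$, adapted for decreasing $t$, such that under $\mathbf P$
\begin{equation}\label{eq:drift}
\Phi_t=\Phi_T+\int_t^TP_{\tau/2}(u_\tau\,\dd\tau+\dd B_\tau),\qquad H(\mathbf P|\mathbf Q)=H(\rho|Q_T)+\frac12\E\int_0^T\|u_t\|_2^2\,\dd t.
\end{equation}
Conversely, a bounded drift of the form $u_t=u_t(\Phi_t)$ defines a law with this entropy.

Suppose that~\eqref{eq:moment} holds under $\mathbf P$ for all $t\in[0,T]$. As $R_t\le\eps^{-\gamma}$, the stochastic integral in It\^o's formula for $U_t(\Phi_t)$ is then a martingale. Using~\eqref{eq:error}, we obtain
\[
\E U_0(\Phi_0)=\E U_T(\Phi_T)+\E\int_0^T\Big(\frac12\|D_t\|_2^2+(D_t,u_t)-\cE_t\Big)\dd t.
\]
We add the entropy and apply~\eqref{eq:errors}:
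\begin{equation}\label{eq:identity}
H(\mathbf P|\mathbf Q)+\E U_0(\Phi_0)=U_T(0)+M^3\cJ(\rho)+\frac12\E\int_0^T\|u_t+D_t\|_2^2\,\dd t+O_A(TM^3).
\end{equation}
Define $c_T=M^{-3}\big[\log\E_{\mathbf Q}e^{-U_0(\Phi_0)}+U_T(0)\big]$.

\begin{proof}[Proof of~\eqref{eq:upper}]
Take $\mathbf P$ proportional to $e^{(G-U_0)(\Phi_0)}\mathbf Q$. The density is bounded, so the entropy is finite. Under $\mathbf P$, the field $\Phi_0$ has law $\nu^G$, and $\Phi_t$ has the law of $P_t\varphi+\zeta_t$ with $\varphi$ distributed according to $\nu^G$. In particular $\rho=\rho_G$. Lemma~\ref{lem:compare}(b) with $g=P_t\ge0$, together with Lemma~\ref{lem:kernel}(c), gives
\[
\big(\E|\Phi_t(x)|^p\big)^{1/p}\lesssim1+m(h)+\ell_t^{-\beta}\lesssim AR_t.
\]
The field $\Psi$ is the sum of $P_{3T/4}\varphi$ and a Gaussian field with covariance at most $P_{T/2}K^{-1}$. So the same argument gives $\|\rho_G\|\lesssim AR_T$. For this choice of $\mathbf P$ we have the exact identity
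\[
M^3\big(c_T+\Pi(G)\big)-U_T(0)=-H(\mathbf P|\mathbf Q)-\E U_0(\Phi_0)+\nu^G(G).
\]
Insert~\eqref{eq:identity} and drop the square.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:lower}]
We may assume that $H(\rho|Q_T)<\infty$. Let $\mathbf P$ be the law of the solution of~\eqref{eq:drift} with initial law $\rho$ and the pointwise truncated drift
\[
u_t=-\big((-b_t)\vee D_t(\Phi_t)\wedge b_t\big).
\]
This drift is bounded and locally Lipschitz. By~\eqref{eq:integrals}, its contribution to $\Phi_t$ is at most $\int_t^Tb_\tau\,\dd\tau\lesssim R_t$ in the supremum norm. The stochastic integral has pointwise variance $O(\ell_t^{-2\beta})$. So~\eqref{eq:moment} holds with $A$ replaced by $A+C$.

We have $|u_t+D_t|=(|D_t|-b_t)_+$. By~\eqref{eq:errors}, the square in~\eqref{eq:identity} therefore contributes $O_A(TM^3)$. Finally, conditioning on $\Phi_0$ and using the entropy inequality gives
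\[
M^3\big(c_T+\Pi(G_T)\big)-U_T(0)=\log\E_{\mathbf Q}\,e^{G(\Phi_T)-U_0(\Phi_0)}\ge\E_\rho G-\E_{\mathbf P}U_0(\Phi_0)-H(\mathbf P|\mathbf Q).
\]
Inserting~\eqref{eq:identity} proves~\eqref{eq:lower}, and completes the proof of Theorem~\ref{thm:effective}.
\end{proof}

\appendix
\section{Auxiliary estimates}\label{app}

\begin{lemma}\label{lem:kernel}
The following hold for $t\in(0,1]$.
\begin{enumerate}[(a)]
\item $0\le P_t\lesssim\ell_t^{-3}$, $\int P_t=e^{-t}$ and $\int|x|^\vartheta P_t(x)\,\dd x\lesssim t^{\vartheta/2s}$.
\item $\|P_t(\cdot+x)+P_t(\cdot-x)-2P_t\|_{(t)}\lesssim(|x|/\ell_t)^\vartheta$ for all $x\in\T$.
\item $\sigma(P_t)^2+(P_tK^{-1})(0)\lesssim\ell_t^{-2\beta}$. This also holds for $t=0$.
\item Fix $t$, and let $\eps\to0$, $M\to\infty$. View kernels as piecewise constant functions on $[-M/2,M/2)^3$, extended by zero. Then $P_t$ and $P_tK^{-1/2}$ converge to their continuum versions, locally uniformly and in $L^1\cap L^2$. The kernel of $K^{1/2}P_t$ stays bounded in $L^1\cap L^2$.
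\item The off-diagonal part of $-\cA$ is nonnegative and reflection positive for planes between sites. If $s<1$, then for every $L$ there is $c_L>0$ such that $-\cA(x)\ge c_L$ for $0<|x|\le L$, provided $\eps$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $\sup P_t$ and item (c) follow by comparing Fourier sums with integrals, since $\hat\cA(k)\asymp|k|^{2s}$ and $|k|\lesssim\eps^{-1}$.

Let $p_u$ be the kernel of $e^{u\Delta_\eps}$ on $\eps\Z^3$, and let $\partial_\eps$ be a difference quotient in a coordinate direction. We use the standard bounds (see, for example, \cite[Appendix~A.1]{DGR})
\[
\int|y|^2p_u(y)\,\dd y=6u,\qquad\int\Big(1+\frac{|y|^2}{u+\eps^2}\Big)|\partial_\eps p_u(y)|\,\dd y\lesssim(u+\eps^2)^{-1/2}.
\]
By subordination, $P_t$ is the periodisation of $e^{-t}\E\,p_{t^{1/s}S}$. Here $S$ is a positive $s$-stable variable, with $S=1$ if $s=1$, and $\E S^\theta<\infty$ for all real $\theta<s$. Periodisation does not increase our weighted norms. As $\vartheta/2<s$, item (a) follows. We also obtain $\|\partial_\eps P_t\|_{(t)}\lesssim\ell_t^{-1}$ for $t\gtrsim\eps^{2s}$.

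For $|x|\ge\ell_t$, item (b) follows from (a). If $0<|x|<\ell_t$, then $t>\eps^{2s}$. Summing the gradient bound along a lattice path gives $\|P_{t/2}(\cdot\pm x)-P_{t/2}\|_{(t)}\lesssim|x|/\ell_t$. Up to sign, the second difference is the convolution of these two first differences. Its norm is therefore $O(|x|^2/\ell_t^2)$, which proves (b).

In (d), boundedness and locally uniform convergence follow from the Fourier representation by dominated convergence. The kernels $P_t$ and $P_tK^{-1/2}=\pi^{-1/2}\int_0^\infty P_{t+u}u^{-1/2}\,\dd u$ are nonnegative and have mass $e^{-t}$. So Scheff\'e's lemma gives convergence in $L^1$, and hence in $L^2$. The $L^2$ bound on $K^{1/2}P_t$ follows from Plancherel's identity. For the $L^1$ bound, write $K^{1/2}=c\int_0^\infty(1-P_u)u^{-3/2}\,\dd u$. By (a) and (b), $\|(1-P_u)P_t\|_1\lesssim_t1\wedge u^{\vartheta/2s}$, and $\vartheta/2s>1/2$.

The first assertion in (e) is classical for $s=1$. For $s<1$ and $x\ne0$ we have
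\[
-\cA(x)=c\int_0^\infty a^s(a-\Delta_\eps)^{-1}(x)\,\dd a=c'\int_0^\infty e^{u\Delta_\eps}(x)\,u^{-1-s}\,\dd u,\qquad c,c'>0.
\]
Each resolvent is the covariance of a nearest-neighbour Gaussian field on a torus with an even number of sites in each direction. It is therefore nonnegative and reflection positive. For the lower bound, restrict the second integral to $u\in[1,2]$, where $p_u$ converges locally uniformly to the Gaussian kernel.
\end{proof}

\end{document}
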